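\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\COR}{cor}
\DeclareMathOperator{\BDR}{bdr}
\DeclareMathOperator{\RE}{Re}

\title[Bilinear ergodic averages]{Bilinear ergodic averages in finite von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bilinear ergodic averages of two commuting trace preserving $\Z^d$-actions on a finite von Neumann algebra converge in norm and bilaterally almost uniformly. No ergodicity is assumed. This answers the question of Austin, Eisner and Tao on the convergence of triple correlation averages, and it extends Bourgain's double recurrence theorem to von Neumann algebras. A short separate argument gives a negative answer to their question on fourfold recurrence in ergodic systems.
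\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge1$ and let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$. Let $\alpha$ and $\beta$ be actions of $\Z^d$ on $\cM$ by trace preserving $*$-automorphisms, and assume $\alpha_n\beta_{n'}=\beta_{n'}\alpha_n$ for all $n,n'\in\Z^d$. This paper concerns the averages
\[
A_N(a,b)=\frac1{N^d}\sum_{n\in\{1,\dots,N\}^d}\alpha_n(a)\beta_n(b).
\]
We prove their convergence by treating them as bilinear multipliers whose symbols concentrate near a subgroup of the frequency space.

We write $L^p(\cM)$ for the noncommutative Lebesgue space with norm $\|x\|_p=\tau(|x|^p)^{1/p}$, and $L^\infty(\cM)=\cM$ with the operator norm. A sequence $x_N$ in $L^1(\cM)$ converges to $x$ \emph{bilaterally almost uniformly} if for every $\delta>0$ there is a projection $e\in\cM$ with
\[
\tau(1-e)\le\delta,\qquad \lim_{N\to\infty}\|e(x_N-x)e\|_\infty=0.
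\]
For abelian $\cM$ this is almost everywhere convergence, by Egorov's theorem.

\begin{theorem}\label{main}
Let $\cM$, $\tau$, $\alpha$ and $\beta$ be as above.

For all $a,b\in L^2(\cM)$, the averages $A_N(a,b)$ converge bilaterally almost uniformly and in $L^1(\cM)$.

If $a\in L^p(\cM)$, $b\in L^q(\cM)$ and $1/p+1/q=1/r$ with $1\le r<\infty$, then they converge in $L^r(\cM)$.
\end{theorem}

The projection $e$ acts on both sides in our conclusion. We do not prove one-sided almost uniform convergence, and we make no claim that the exponent $2$ in the first assertion is optimal.

The basic special case is $d=1$ with $\alpha_n=\sigma^n$ and $\beta_n=\sigma^{2n}$ for one automorphism $\sigma$. Austin, Eisner and Tao \cite{AET} studied the averages
\begin{equation}\label{e:aet}
\frac1N\sum_{n=1}^N\tau\big(a_0\,\sigma^n(a_1)\cdots\sigma^{(k-1)n}(a_{k-1})\big),\qquad a_j\in\cM,
\end{equation}
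following earlier work such as \cite{NSZ}. They proved convergence for every $k$ in asymptotically abelian systems and for $k=3$ in ergodic systems. They showed that it can fail for $k\ge4$, and they left the general case $k=3$ open. That case does not reduce to the ergodic one, since the fixed point algebra need not be central. We know of no later solution. Theorem~\ref{main} shows that \eqref{e:aet} always converges for $k=3$.

The other question singled out in \cite{AET} concerns ergodic systems, $k=4$ and $a_0=\dots=a_3\ge0$ with positive trace. It asks whether the summands in \eqref{e:aet} have positive real part on a set of $n$ of positive density. The answer is negative.

\begin{theorem}\label{second}
Let $k\ge4$. There are $(\cM,\tau)$ as above, an ergodic trace preserving automorphism $\sigma$ and a positive $a\in\cM$ with $\tau(a)=1$ such that for all $n\ne0$
\[
\RE\tau\big(a\,\sigma^n(a)\cdots\sigma^{(k-1)n}(a)\big)\le-\tfrac12 .
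\]
\end{theorem}

This complement is independent of the rest of the paper. It uses the square groups of \cite{AET}, together with an imaginary coefficient and a tensor power.

Concerning individual convergence, the linear theory goes back to Lance \cite{L} and Yeadon \cite{Y}. It was extended to $L^p$ in \cite{JX} and to group actions in \cite{HLW}. The recent papers \cite{HLRW} and \cite{CLZ} treat linear averages along polynomial and random sequences. We are not aware of an earlier individual theorem for bilinear averages in general finite von Neumann algebras, even in the ergodic case.

For abelian $\cM$, norm convergence for two commuting transformations is due to Conze and Lesigne \cite{CL}, with a quantitative form in \cite{DKST}. Almost everywhere convergence for two powers of one transformation is Bourgain's double recurrence theorem \cite{B}. The pointwise problem for a general commuting pair is tied to the triangular Hilbert transform, see \cite{DT}, for which maximal and variational bounds were recently proved in \cite{O1} and \cite{O2}. Our claim of novelty concerns nonabelian algebras. These are not covered by the Banach valued time-frequency analysis of \cite{AU} and \cite{DLMV}. For noncommutative Lebesgue spaces that theory requires $\sum_j1/\max\{p_j,p_j'\}>1$, which no H\"older triple satisfies.

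Our proof has some resemblance to the work of Fraccaroli, Saari and Thiele \cite{FST} on uniform bounds for bilinear multipliers. They divide each tree of frequency boxes into a core and a boundary. The boundary carries the orthogonality, and it is estimated by H\"older's inequality with one supremum and two square sums. The core is treated by separate statements about phase space projections. Our argument has a similar division and a similar use of H\"older's inequality. A von Neumann algebra has no spatial cubes from which to select trees, so we localize in phase space by the spectral projections of the frequency blocks of the inputs. We then bound the boundary terms by the amount of energy that the core loses from one scale to a finer one.

The energy is $\tau(G^{3/2})$, where $G$ is the Gram operator of two adjacent inputs. We take it from \cite{O1}. Two further ideas also come from there: to bound a cyclic trace by three second order quantities of this energy, and to pay for a scale dependent input by a row and column estimate for the derivative of the energy. In \cite{O1} the matrices are indexed by points of space, the energy evolves by a heat flow, and single entries are switched on and off. Here the blocks are cut out by sharp frequency projections, and the heat equation is replaced by inequalities like those for conditional entropy. The scale dependent input is a monotone family of operators that need not commute with anything. No estimate from \cite{FST} or \cite{O1} is assumed.

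Section~\ref{s:outline} states four propositions and one elementary lemma. The propositions are proved in Sections~\ref{s:boundary}--\ref{s:model}, each of which refers only to Section~\ref{s:outline}. Theorem~\ref{main} is deduced in Section~\ref{s:main}, and Theorem~\ref{second} is proved in Section~\ref{s:second}.

\section{Outline of the proof}\label{s:outline}

We fix the dimension $d$, an integer $R\ge10$ and the least integer $m$ with $2^m\ge R+1$. Constants $C$ depend only on $d$ and $R$. We also fix a von Neumann algebra $\cN$ with a faithful normal tracial state $\tau$. In the application it is a crossed product of $\cM$. A \emph{spectral measure} is a projection valued Borel measure $P$ on $\T^d=\R^d/\Z^d$ with values in $\cN$ and $P(\T^d)=1$. Different spectral measures are not assumed to commute.

Let $\cD_s$ be the partition of $\T^d$ into the dyadic cubes
\[
I=\theta_I+2^{-s}[0,1)^d,\qquad \theta_I\in2^{-s}\Z^d/\Z^d .
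\]
We write $|\theta|$ for the $\ell^\infty$ distance from $\theta$ to $0$, both in $\T^d$ and in $\R^d$.

\begin{definition}[Core and boundary]
For $s\ge3$, the core of a pair $I,J\in\cD_s$ is the cube
\[
H(I,J)=-\theta_I-\theta_J+2^{-s}[-3,2)^d .
\]
For $s\ge m+3$, the boundary at scale $s$ is the family
\[
\cB_s=\{(I,J,K)\in\cD_s^3\colon 10\le2^s|\theta_I+\theta_J+\theta_K|\le R\}.
\]
\end{definition}

The family $\cB_s$ is invariant under permutations of the three cubes. In Section~\ref{s:main}, we approximate the difference of two consecutive averages by a sum over $\cB_s$. This reduces Theorem~\ref{main} to the following estimate, in which the operators $c_s$ play the role of a truncation scale that depends on the point.

\begin{proposition}[Estimate for the model form]\label{p:model}
Let $P_1,P_2,P_3$ be spectral measures and let $a,b\in\cN$ be contractions. There are numbers $\eta_s\ge0$, $s\ge m+3$, with $\sum_s\eta_s\le C$ and the following property.

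Let $m+3\le s_0<s_1$, and let $c_s\in\cN$ satisfy $1\ge c_{s_0+1}\ge\dots\ge c_{s_1}\ge0$. Then
\begin{equation}\label{e:model}
\sum_{s=s_0+1}^{s_1}\ \sum_{(I,J,K)\in\cB_s}\big|\tau\big(P_1(I)aP_2(J)bP_3(K)c_s\big)\big|
\le C\Big(\sum_{s=s_0+1}^{s_1}\eta_s\Big)^{1/2}.
\end{equation}
\end{proposition}

The proof is in Section~\ref{s:model}. It combines three statements about the following quantities.

\begin{definition}[Energy and interaction]
For positive $X,Y\in\cN$ let
\[
\Phi(X)=\tau(X^{3/2}),\qquad \Phi(X\,|\,Y)=\Phi(X+Y)-\Phi(Y),
\]
\[
D(X,Y)=\Phi(X+Y)-\Phi(X)-\Phi(Y).
\]
\end{definition}

The first statement estimates a single boundary term. It is proved in Section~\ref{s:boundary}.

\begin{proposition}[Boundary estimate]\label{p:boundary}
There is an absolute constant $C$ such that for all $x,y,z\in\cN$
\[
|\tau(xyz)|\le C\big(D(x^*x,yy^*)+D(y^*y,zz^*)+D(z^*z,xx^*)\big).
\]
\end{proposition}

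Each term on the right involves only two of the inputs. We sum these terms with the help of two sizes.

\begin{definition}[Sizes]\label{d:sizes}
Let $(P,P',P'')$ be an ordered triple of spectral measures and let $x,y\in\cN$. For Borel sets $I,S\subset\T^d$ write
\[
X(I,S)=P(I)xP'(S)x^*P(I),\qquad Y(I,S)=P(I)yP''(S)y^*P(I).
\]
Define
\begin{align*}
\Sigma^{\BDR}_s(x,y)&=\sum_{(I,J,K)\in\cB_s}D\big(X(I,J),Y(I,K)\big),\\
\Sigma^{\COR}_s(x,y)&=\sum_{I,J\in\cD_s}\Phi\big(X(I,J)+Y(I,H(I,J))\big),\\
\cE_s(x,y)&=\Sigma^{\COR}_s(x,y)+2^{md}\,\Sigma^{\COR}_s(0,y).
\end{align*}
\end{definition}

The next proposition takes the place of a tree selection. It is proved in Section~\ref{s:core}.

\begin{proposition}[Decay of the core]\label{p:core}
For every triple of spectral measures, all $x,y\in\cN$ and all $s\ge m+3$,
\[
0\le\Sigma^{\BDR}_s(x,y)\le(2R+1)^d\big(\cE_{s-m}(x,y)-\cE_s(x,y)\big).
\]
\end{proposition}

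The right hand side telescopes when $x$ is fixed. The last proposition, proved in Section~\ref{s:stable}, allows $x$ to vary with the scale.

\begin{proposition}[Stability of the core]\label{p:stable}
Fix a triple of spectral measures, $s\ge3$ and a contraction $y\in\cN$. Then $0\le\cE_s(x,y)\le C$ for every contraction $x$. If $0\le c'\le c\le1$ in $\cN$ and $0<\varepsilon\le1$, then
\begin{equation}\label{e:stable}
|\cE_s(\varepsilon c,y)-\cE_s(\varepsilon c',y)|\le C\varepsilon^2\tau(c-c').
\end{equation}
\end{proposition}

\subsection*{Complementary facts}
The proofs use the following standard properties of the energy.

\begin{lemma}\label{l:energy}
\begin{enumerate}
\item If $G_t$ is a continuously differentiable path of positive elements of $\cN$, then $\frac{d}{dt}\Phi(G_t)=\frac32\tau(G_t^{1/2}\dot G_t)$.
\item The quantity $\Phi(X\,|\,Y)$ is nondecreasing in $Y$ and superadditive in $X$. In particular $\Phi$ is superadditive. The quantity $D(X,Y)$ is symmetric, nonnegative and nondecreasing in each variable.
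\item If $p_1,\dots,p_k\in\cN$ are mutually orthogonal projections and $G\ge0$, then $\sum_j\Phi(p_jGp_j)\le\Phi(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity $\frac d{dt}\tau(f(G_t))=\tau(f'(G_t)\dot G_t)$ holds for polynomials $f$ by cyclicity of the trace. It extends to $f(u)=u^{3/2}$ by approximation in $C^1$ on a bounded interval. This proves (1), and it gives
\begin{equation}\label{e:cond}
\Phi(X\,|\,Y)=\frac32\int_0^1\tau\big(X(Y+tX)^{1/2}\big)\,dt .
\end{equation}
The square root is operator monotone, so \eqref{e:cond} is nondecreasing in $Y$. The rest of (2) follows from the identities
\begin{align*}
\Phi(X_1+X_2\,|\,Y)&=\Phi(X_1\,|\,Y)+\Phi(X_2\,|\,Y+X_1),\\
D(X,Y)&=\Phi(X\,|\,Y)-\Phi(X\,|\,0).
\end{align*}
The sum in (3) equals $\Phi(\sum_jp_jGp_j)$. The operator $\sum_jp_jGp_j$ is the average of $wGw$ over the contractions $w=\sum_j\pm p_j$. Hence its $L^{3/2}$ norm is at most that of $G$.
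\end{proof}

\section{Proof of Proposition~\ref{p:boundary}. Boundary estimate}\label{s:boundary}

For $X\ge0$ and $l\in\Z$ write
\[
\pi_l(X)=1_{(4^{l-1},4^l]}(X),\qquad X^{\le l}=X\,1_{[0,4^l]}(X).
\]

\begin{lemma}\label{l:lower}
For positive $X,Y\in\cN$,
\[
\sum_{l\in\Z}2^l\,\tau\big(\pi_l(X)Y^{\le l}\big)\le C\,D(X,Y).
\]
\end{lemma}

\begin{proof}
We use \eqref{e:cond} with the roles of $X$ and $Y$ exchanged, and the formula $G^{1/2}=\frac1\pi\int_0^\infty G(\lambda+G)^{-1}\lambda^{-1/2}\,d\lambda$. With $Z=\lambda+tY$ this gives
\[
D(X,Y)=\frac3{2\pi}\int_0^\infty\int_0^1\tau\big(Y[Z^{-1}-(Z+X)^{-1}]\big)\,dt\,\lambda^{1/2}\,d\lambda .
\]
Since $Z^{-1}\le\lambda^{-1}$,
\begin{align*}
Z^{-1}-(Z+X)^{-1}&=Z^{-1}X^{1/2}\big(1+X^{1/2}Z^{-1}X^{1/2}\big)^{-1}X^{1/2}Z^{-1}\\
&\ge\lambda Z^{-1}X(\lambda+X)^{-1}Z^{-1}.
\end{align*}
Moreover $\int_0^1\lambda YZ^{-2}\,dt=Y(\lambda+Y)^{-1}$. Therefore
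\[
D(X,Y)\ge\frac3{2\pi}\int_0^\infty\tau\big(X(\lambda+X)^{-1}\,Y(\lambda+Y)^{-1}\big)\lambda^{1/2}\,d\lambda .
\]
For $4^{l-1}<\lambda\le4^l$ we have
\[
X(\lambda+X)^{-1}\ge\tfrac15\pi_l(X),\qquad Y(\lambda+Y)^{-1}\ge\tfrac12\,4^{-l}\,Y^{\le l}.
\]
The integral of $\lambda^{1/2}$ over this interval is $\frac7{12}8^l$. Summing in $l$ proves the lemma.
\end{proof}

We localize $x$ by setting
\[
x_l=x\,\pi_l(x^*x)=\pi_l(xx^*)\,x,\qquad x_{\le l}=x\,1_{[0,4^l]}(x^*x),
\]
and likewise $y$ and $z$. Both $x_l$ and $x_{\le l}$ have norm at most $2^l$, and
\[
x_{\le l}^*x_{\le l}=(x^*x)^{\le l},\qquad x_{\le l}x_{\le l}^*=(xx^*)^{\le l}.
\]
Telescoping $\tau(x_{\le l}y_{\le l}z_{\le l})$ in $l$ gives
\begin{equation}\label{e:telescope}
\tau(xyz)=\sum_{l\in\Z}\big[\tau(x_ly_{\le l}z_{\le l})+\tau(y_lz_{\le l}x_{\le l-1})+\tau(z_lx_{\le l-1}y_{\le l-1})\big].
\end{equation}
For $l',l''\le l$, H\"older's inequality with exponents $(\infty,2,2)$ yields
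\begin{align*}
|\tau(x_ly_{\le l'}z_{\le l''})|
&\le2^l\,\|\pi_l(x^*x)y_{\le l'}\|_2\,\|z_{\le l''}\pi_l(xx^*)\|_2\\
&\le2^l\tau\big(\pi_l(x^*x)(yy^*)^{\le l}\big)+2^l\tau\big(\pi_l(xx^*)(z^*z)^{\le l}\big).
\end{align*}
By Lemma~\ref{l:lower}, the sum of the last line over $l$ is at most
\[
C\big(D(x^*x,yy^*)+D(xx^*,z^*z)\big).
\]
This bounds the first terms in \eqref{e:telescope}. The other terms follow by permuting $x,y,z$ cyclically. \qed

\section{Proof of Proposition~\ref{p:core}. Decay of the core}\label{s:core}

\subsection*{Geometry}
For $t\ge3$ let $\cH_t$ be the family of cubes $\theta+2^{-t}[0,5)^d$ with $\theta\in2^{-t}\Z^d/\Z^d$. For fixed $I\in\cD_t$, the map $J\mapsto H(I,J)$ is a bijection from $\cD_t$ onto $\cH_t$.

A cube in $\cH_{s-m}$ with corner $2^{m-s}k$ splits into $2^{md}$ cubes of $\cH_s$, which we call its descendants. Their corners are $2^{-s}(2^mk+5j)$ with $j\in\{0,\dots,2^m-1\}^d$. Since $5$ is invertible modulo $2^m$, each cube in $\cH_s$ is a descendant of exactly one cube in $\cH_{s-m}$.

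For $I\in\cD_s$, let $I^+$ be the cube in $\cD_{s-m}$ that contains it.

\begin{lemma}\label{l:geometry}
Let $(I,J,K)\in\cB_s$. Then $H(I,J)\cup K\subset H(I^+,J^+)$, and no cube in $\cH_s$ meets both $H(I,J)$ and $K$.
\end{lemma}

\begin{proof}
Let $\zeta=-\theta_I-\theta_J$. The point $-\theta_{I^+}-\theta_{J^+}$ lies in $\zeta+2^{m-s}[0,2)^d$. Hence
\[
H(I^+,J^+)\supset\zeta+2^{m-s}[-1,1)^d\supset\zeta+2^{-s}[-R,R+1)^d,
\]
and the last set contains $H(I,J)$ and $K$.

Now measure from $\zeta$ in units of $2^{-s}$. In some coordinate, $K$ projects to an arc $[k,k+1)$ with $10\le|k|\le R$, while $H(I,J)$ projects to $[-3,2)$. The circle has length $2^s\ge8(R+1)$, so the two arcs are at distance at least $6$. A cube in $\cH_s$ projects to an arc of length $5$.
\end{proof}

\subsection*{One boundary box}
For $I\in\cD_s$ and $H^+\in\cH_{s-m}$ define
\[
\Gamma(I,H^+)=\Phi(Y(I,H^+))-\sum_{H'}\Phi(Y(I,H')),
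\]
where $H'$ runs over the descendants of $H^+$. The operator $Y(I,S)$ is additive in $S$, so $\Gamma\ge0$ by Lemma~\ref{l:energy}(2).

Fix $(I,J,K)\in\cB_s$. Abbreviate
\[
H=H(I,J),\quad H^+=H(I^+,J^+),\quad X=X(I,J),\quad Y_S=Y(I,S).
\]
Let $S$ be the union of the descendants of $H^+$ that meet $K$. By Lemma~\ref{l:geometry}, we have $K\subset S$ and $H\subset H^+\setminus S$. Monotonicity of $D$ and superadditivity of $\Phi$ give
\[
D(Y_H,Y_K)\le D(Y_{H^+\setminus S},Y_S)\le\Gamma(I,H^+).
\]
We also have $Y_{H^+}\ge Y_H+Y_K$. Hence, by Lemma~\ref{l:energy}(2),
\begin{align*}
\Phi(X\,|\,Y_{H^+})&\ge\Phi(X\,|\,Y_H+Y_K)\\
&=\Phi(X\,|\,Y_H)+D(X+Y_H,Y_K)-D(Y_H,Y_K)\\
&\ge\Phi(X\,|\,Y_H)+D(X,Y_K)-\Gamma(I,H^+).
\end{align*}
The equality is seen by expanding both sides in terms of $\Phi$. We have shown
\begin{equation}\label{e:onebox}
D(X,Y_K)\le\Phi(X\,|\,Y_{H^+})-\Phi(X\,|\,Y_H)+\Gamma(I,H^+).
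\end{equation}
The right hand side does not depend on $K$. For each pair $(I,J)$ there are at least one and at most $(2R+1)^d$ cubes $K$ with $(I,J,K)\in\cB_s$. It remains to bound the sum of the right hand side over $I,J\in\cD_s$ by $\cE_{s-m}(x,y)-\cE_s(x,y)$.

\subsection*{Summation}
Let
\[
F=\sum_{I\in\cD_s}\ \sum_{H^+\in\cH_{s-m}}\Phi(Y(I,H^+)).
\]
Lemma~\ref{l:energy}(3), applied to the projections $P(I)$ with $I\subset I^+$, gives
\begin{equation}\label{e:F}
F\le\Sigma^{\COR}_{s-m}(0,y).
\end{equation}
We sum the first term in \eqref{e:onebox} over $J\subset J^+$ by superadditivity, and then over $I\subset I^+$ by Lemma~\ref{l:energy}(3). This yields
\begin{align*}
\sum_{I,J}\Phi(X\,|\,Y_{H^+})
&\le\sum_{I\in\cD_s}\ \sum_{J^+\in\cD_{s-m}}\Phi\big(X(I,J^+)+Y(I,H(I^+,J^+))\big)-F\\
&\le\Sigma^{\COR}_{s-m}(x,y)-F.
\end{align*}
For the other two terms we have the identities
\begin{align*}
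\sum_{I,J}\Phi(X\,|\,Y_H)&=\Sigma^{\COR}_s(x,y)-\Sigma^{\COR}_s(0,y),\\
\sum_{I,J}\Gamma(I,H^+)&=2^{md}\big(F-\Sigma^{\COR}_s(0,y)\big).
\end{align*}
The second one holds because each pair $(I,H^+)$ arises from $2^{md}$ cubes $J$, and each cube in $\cH_s$ is a descendant exactly once. The total is therefore at most
\[
\Sigma^{\COR}_{s-m}(x,y)-\Sigma^{\COR}_s(x,y)+(2^{md}-1)\big(F-\Sigma^{\COR}_s(0,y)\big).
\]
The last bracket is nonnegative because $\Gamma\ge0$. By \eqref{e:F}, the total is at most $\cE_{s-m}(x,y)-\cE_s(x,y)$. \qed

\section{Proof of Proposition~\ref{p:stable}. Stability of the core}\label{s:stable}

Let $x$ be a contraction and let $G_{IJ}=X(I,J)+Y(I,H(I,J))$. For fixed $I$, the cubes $H(I,J)$ cover each point of $\T^d$ exactly $5^d$ times. Hence
\begin{equation}\label{e:rows}
\sum_{I,J\in\cD_s}G_{IJ}=\sum_{I\in\cD_s}P(I)(xx^*+5^dyy^*)P(I)\le1+5^d .
\end{equation}
As $G_{IJ}\le2$, we have $\Phi(G_{IJ})\le\sqrt2\,\tau(G_{IJ})$. This proves $\cE_s(x,y)\le C$.

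Now let $h=c-c'\ge0$ and $x=x_t=\varepsilon(c'+th)$ for $0\le t\le1$. Then $0\le x_t\le\varepsilon$. Since $G_{IJ}^{1/2}=G_{IJ}^{1/2}P(I)$, Lemma~\ref{l:energy}(1) gives
\[
\frac d{dt}\cE_s(x_t,y)=3\varepsilon\RE\sum_{I,J}\tau\big(G_{IJ}^{1/2}h^{1/2}\cdot h^{1/2}P'(J)x_tP(I)\big).
\]
By the Cauchy--Schwarz inequality, the modulus of the sum is at most
\[
\tau\Big(h\sum_{I,J}G_{IJ}\Big)^{1/2}\ \tau\Big(h\sum_{I,J}P'(J)x_tP(I)x_tP'(J)\Big)^{1/2}.
\]
The second inner sum equals $\sum_JP'(J)x_t^2P'(J)$, which is at most $\varepsilon^2$. Together with \eqref{e:rows}, this bounds the modulus of the derivative by $3(1+5^d)^{1/2}\varepsilon^2\tau(h)$. Integration in $t$ gives \eqref{e:stable}. \qed

\section{Proof of Proposition~\ref{p:model}. Model form}\label{s:model}

Let $\cE^1_s$, $\cE^2_s$ and $\cE^3_s$ be the energies of Definition~\ref{d:sizes} for the triples
\[
(P_1,P_3,P_2),\qquad(P_2,P_1,P_3),\qquad(P_3,P_1,P_2),
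\]
in this order. Write $\Delta^\nu_s=\cE^\nu_{s-m}-\cE^\nu_s$ and define
\[
\eta_s=\Delta^1_s(0,a)+\Delta^2_s(a^*,b)+\Delta^3_s(0,b^*).
\]
These numbers are nonnegative by Proposition~\ref{p:core}. Their sum telescopes in each residue class modulo $m$, so it is at most $C$ by Proposition~\ref{p:stable}.

Let $\Lambda$ be the left hand side of \eqref{e:model} and let $0<\varepsilon\le1$. We apply Proposition~\ref{p:boundary} to
\[
x=P_1(I)aP_2(J),\qquad y=P_2(J)bP_3(K),\qquad z=\varepsilon P_3(K)c_sP_1(I).
\]
By the symmetry of $\cB_s$, the sum of each of the three interactions over $\cB_s$ is a boundary size for one of the three triples above. Proposition~\ref{p:core} gives
\begin{equation}\label{e:three}
\varepsilon\Lambda\le C\sum_{s=s_0+1}^{s_1}\big[\Delta^1_s(\varepsilon c_s,a)+\Delta^2_s(a^*,b)+\Delta^3_s(\varepsilon c_s,b^*)\big].
\end{equation}

Consider the first term. Put $\Psi_s(c)=\cE^1_s(\varepsilon c,a)-\cE^1_s(0,a)$, and set $c_s=c_{s_0+1}$ for $s\le s_0$. Then
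\begin{multline*}
\Delta^1_s(\varepsilon c_s,a)-\Delta^1_s(0,a)\\
=\big[\Psi_{s-m}(c_s)-\Psi_{s-m}(c_{s-m})\big]+\big[\Psi_{s-m}(c_{s-m})-\Psi_s(c_s)\big].
\end{multline*}
By \eqref{e:stable}, the first bracket is at most $C\varepsilon^2\tau(c_{s-m}-c_s)$, and these bounds sum to at most $Cm\varepsilon^2$. The second bracket telescopes in each residue class modulo $m$, and $|\Psi_s(c_s)|\le C\varepsilon^2$ by \eqref{e:stable} with $c'=0$. So its sum is also at most $Cm\varepsilon^2$.

The third term in \eqref{e:three} is treated in the same way, with $\cE^3_s$ and $b^*$. With $\eta=\sum_{s=s_0+1}^{s_1}\eta_s$ we obtain
\[
\varepsilon\Lambda\le C(\eta+\varepsilon^2).
\]
If $\eta>0$, take $\varepsilon=\min\{1,\eta^{1/2}\}$ and recall $\eta\le C$. If $\eta=0$, let $\varepsilon\to0$. In both cases $\Lambda\le C\eta^{1/2}$. \qed

\section{Proof of Theorem~\ref{main}}\label{s:main}

We use a form of the usual duality for noncommutative maximal functions, see \cite{J} and \cite{JX}.

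\begin{lemma}\label{l:majorant}
Let $z_1,z_2,\dots\in\cM$ be self-adjoint and let $\omega\ge0$. Assume that $\sum_{l=1}^L\tau(z_lh_l)\le\omega$ for all $L$ and all positive $h_l\in\cM$ with $\sum_lh_l\le1$. Then there is a positive $g\in L^1(\cM)$ with $\tau(g)\le\omega$ and $z_l\le g$ for all $l$.
\end{lemma}

\begin{proof}
On $L$-tuples of self-adjoint elements consider the sublinear functional
\[
\mathfrak p(y)=\inf\{\tau(g)\colon g\in\cM,\ g\ge0,\ g\ge y_l\text{ for }1\le l\le L\}.
\]
By the Hahn--Banach theorem, there is a linear functional $\sum_l\ell_l(y_l)\le\mathfrak p(y)$ with equality at $(z_1,\dots,z_L)$. Since $\mathfrak p$ vanishes on nonpositive tuples, each $\ell_l$ is positive. Testing on $(g,\dots,g)$ gives $\sum_l\ell_l\le\tau$. Thus $\ell_l=\tau(h_l\,\cdot)$ with positive $h_l\in\cM$ and $\sum_lh_l\le1$. It follows that $z_1,\dots,z_L$ have a positive majorant $g_L$ with $\tau(g_L)\le\omega+1/L$.

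Let $\gamma$ be a weak$^*$ cluster point of the functionals $\tau(g_L\,\cdot)$ in $\cM^*$. Then $\gamma\ge0$, $\gamma(1)\le\omega$ and $\gamma\ge\tau(z_l\,\cdot)$ for all $l$. The decomposition of a functional into normal and singular parts is linear, and both parts of a positive functional are positive \cite[Theorem III.2.14]{T}. So the normal part of $\gamma$ has the same three properties. Its density is the required $g$.
\end{proof}

We shall prove the following statement for $a,b\in L^2(\cM)$. For each $\delta>0$ there are a projection $e\in\cM$ and $N_0$ such that
\begin{equation}\label{e:cauchy}
\tau(1-e)\le\delta,\qquad\sup_{N,N'\ge N_0}\|e(A_N(a,b)-A_{N'}(a,b))e\|_\infty\le\delta .
\end{equation}
Assume first that $a$ and $b$ are contractions in $\cM$, and fix $0<\delta<1$.

\subsection*{Smooth averages}
Let $\psi=1_{(0,1]^d}$. There are a Schwartz function $\varphi$ and numbers $0<\kappa<\kappa'$ such that $\|\varphi-\psi\|_{L^1}\le\delta$, and such that $\widehat\varphi(\xi)=\int\varphi(x)e^{-2\pi ix\cdot\xi}\,dx$ equals $1$ for $|\xi|\le\kappa$ and $0$ for $|\xi|\ge\kappa'$. Indeed, let $\widehat\chi$ be smooth, compactly supported and equal to $1$ near $0$, and let $\chi_v(x)=v^{-d}\chi(x/v)$. Since $\int\psi=1$, the function
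\[
\varphi=\psi*\chi_{1/v}+(\chi_v-\psi*\chi_v)
\]
has these properties for large $v$.

Define
\[
S_t=\sum_{n\in\Z^d}t^{-d}\varphi(n/t)\,\alpha_n(a)\beta_n(b)\in\cM .
\]
For large $t$, the Riemann sum $\sum_nt^{-d}|\varphi-\psi|(n/t)$ is at most $2\delta$. If $t\le N\le(1+\delta/d)t$, then
\[
\sum_n|N^{-d}\psi(n/N)-t^{-d}\psi(n/t)|\le2\big(1-(\lfloor t\rfloor/N)^d\big)\le2\delta+2d/t .
\]
Hence, for all large $t$,
\begin{equation}\label{e:smooth}
\|A_N(a,b)-S_t\|_\infty\le5\delta\qquad\text{if }t\le N\le(1+\delta/d)t .
\end{equation}

\subsection*{Discretization of the frequencies}
Let $\cN$ be the crossed product of $\cM$ by the action $(n,n')\mapsto\alpha_n\beta_{n'}$ of $\Z^{2d}$, with its canonical trace and its implementing unitaries $\lambda_{(n,n')}$. Let $\mathbb E\colon\cN\to\cM$ be the trace preserving conditional expectation. Set
\[
U^1_n=\lambda_{(n,0)},\qquad U^2_n=\lambda_{(-n,n)},\qquad U^3_n=\lambda_{(0,-n)}.
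\]
Then $\alpha_n(a)\beta_n(b)=U^1_naU^2_nbU^3_n$. Each $U^\nu$ is a unitary representation of $\Z^d$, so there are spectral measures with $U^\nu_n=\int e^{2\pi in\cdot\theta}\,dP_\nu(\theta)$. The unitaries
\[
U^\nu_{n,s}=\sum_{I\in\cD_s}e^{2\pi in\cdot\theta_I}P_\nu(I)
\]
satisfy $\|U^\nu_n-U^\nu_{n,s}\|_\infty\le2\pi d|n|2^{-s}$.

For $u>0$ and $t=u2^s\ge1$ let
\[
T^u_s=\sum_{n\in\Z^d}t^{-d}\varphi(n/t)\,U^1_{n,s}\,a\,U^2_{n,s}\,b\,U^3_{n,s}.
\]
The sums $\sum_nt^{-d}|\varphi(n/t)|\,|n/t|$ are bounded for $t\ge1$, so $\|T^u_s-S_t\|_\infty\le C_\varphi u$. Fix $0<u_0\le\kappa/20$ with $2C_\varphi u_0\le\delta$. For $u\in[u_0,2u_0]$ and large $s$ we then have
\begin{equation}\label{e:lattice}
\|\mathbb ET^u_s-S_{u2^s}\|_\infty\le\delta .
\end{equation}

For $Q=(I,J,K)\in\cD_s^3$ write
\[
\theta_Q=\theta_I+\theta_J+\theta_K,\qquad W_Q=P_1(I)aP_2(J)bP_3(K).
\]
By Poisson summation,
\[
T^u_s=\sum_{Q\in\cD_s^3}\mu_{u2^s}(\theta_Q)W_Q,\qquad\mu_t(\theta)=\sum_{k\in\Z^d}\widehat\varphi(t(k-\theta)).
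\]
If $t>2\kappa'$, at most one term of the last sum is nonzero. Then $|\mu_t|\le2$, and $\mu_t(\theta)$ equals $1$ for $|\theta|\le\kappa/t$ and $0$ for $|\theta|\ge\kappa'/t$.

Fix an integer $R\ge2\kappa'/u_0+3$. We claim that for $u,u'\in[u_0,2u_0]$ and large $s$,
\begin{equation}\label{e:whitney}
T^u_s-T^{u'}_{s-1}=\sum_{Q\in\cB_s}\gamma_QW_Q,\qquad|\gamma_Q|\le4 .
\end{equation}
For $Q\in\cD_s^3$, let $Q'\in\cD_{s-1}^3$ be the triple of parents, so that $|\theta_Q-\theta_{Q'}|\le3\cdot2^{-s}$. The coefficient of $W_Q$ on the left is
\[
\gamma_Q=\mu_{u2^s}(\theta_Q)-\mu_{u'2^{s-1}}(\theta_{Q'}).
\]
If $2^s|\theta_Q|<10$, both terms equal $1$, because $u,u'\le\kappa/10$. If $2^s|\theta_Q|>R$, both vanish. This proves \eqref{e:whitney}.

\subsection*{Bounded inputs}
Fix $u\in[u_0,2u_0]$ and a large $s_0$. For $s>s_0$ put $z_s=\mathbb E(T^u_s-T^{u_0}_{s_0})$, and put $z_{s_0}=0$. Let $h_{s_0+1},\dots,h_{s_1}\in\cM$ be positive with sum at most $1$, and set $c_s=\sum_{s'\ge s}h_{s'}$. Summation by parts, \eqref{e:whitney} and Proposition~\ref{p:model} give
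\[
\Big|\sum_s\tau(z_sh_s)\Big|=\Big|\sum_s\tau\big((z_s-z_{s-1})c_s\big)\Big|
\le C\Big(\sum_{s>s_0}\eta_s\Big)^{1/2}=:\omega(s_0).
\]
Here we dropped $\mathbb E$ under the trace, which is allowed since $c_s\in\cM$. The numbers $\eta_s$ do not depend on $s_0$, so $\omega(s_0)\to0$ as $s_0\to\infty$.

Apply Lemma~\ref{l:majorant} to each of the four sequences $\RE(i^jz_s)$, $0\le j\le3$, and add the majorants. We get $g\ge0$ with $\tau(g)\le4\omega(s_0)$ such that the real and imaginary parts of every $z_s$ lie between $-g$ and $g$. The projection $e_u=1_{[0,\delta]}(g)$ satisfies
\begin{equation}\label{e:eu}
\tau(1-e_u)\le4\omega(s_0)/\delta,\qquad\sup_{s>s_0}\|e_uz_se_u\|_\infty\le2\delta .
\end{equation}

Choose a finite set $\mathcal U\subset[u_0,2u_0]$ such that the intervals $[u,(1+\delta/d)u]$ with $u\in\mathcal U$ cover $[u_0,2u_0]$. Let $e=\bigwedge_{u\in\mathcal U}e_u$, with $s_0$ so large that $\tau(1-e)\le\delta$. Every sufficiently large $N$ satisfies $u2^s\le N\le(1+\delta/d)u2^s$ for some $u\in\mathcal U$ and $s>s_0$. By \eqref{e:smooth}, \eqref{e:lattice} and \eqref{e:eu},
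\[
\|e(A_N(a,b)-\mathbb ET^{u_0}_{s_0})e\|_\infty\le8\delta .
\]
As $\delta$ was arbitrary, \eqref{e:cauchy} holds for contractions, and by scaling for all $a,b\in\cM$.

For any $x\in\cM$ and any projection $e$,
\[
\|x\|_2\le\|exe\|_\infty+2\|x\|_\infty\tau(1-e)^{1/2}.
\]
So \eqref{e:cauchy} shows that the bounded sequence $A_N(a,b)$ converges in $L^2(\cM)$, and hence in every $L^r(\cM)$ with $r<\infty$. H\"older's inequality gives $\|A_N(a,b)\|_r\le\|a\|_p\|b\|_q$. The norm convergence in Theorem~\ref{main} follows by density.

\subsection*{Square integrable inputs}
We use the weak type maximal ergodic theorem, proved in \cite{Y} for $d=1$ and in \cite{HLW} for groups of polynomial growth. It gives $C_d$ such that for every trace preserving action $\alpha$ of $\Z^d$, every positive $w\in L^1(\cM)$ and every $\lambda>0$, there is a projection $e$ with
\[
\tau(1-e)\le C_d\frac{\|w\|_1}\lambda,\qquad
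\sup_N\Big\|N^{-d}\sum_{n\in\{1,\dots,N\}^d}e\,\alpha_n(w)\,e\Big\|_\infty\le\lambda .
\]
(The symmetric cubes of \cite{HLW} dominate ours by positivity.)

Let $x,y\in L^2(\cM)$. Apply this theorem to $xx^*$ and $\alpha$, and to $y^*y$ and $\beta$. Let $e$ be the infimum of the two projections. The inequality
\[
\Big\|\sum_nx_ny_n\Big\|_\infty\le\Big\|\sum_nx_nx_n^*\Big\|_\infty^{1/2}\Big\|\sum_ny_n^*y_n\Big\|_\infty^{1/2},
\]
with $x_n=e\alpha_n(x)$ and $y_n=\beta_n(y)e$, shows that the levels $\lambda$ can be chosen so that
\[
\tau(1-e)\le\delta/3,\qquad\sup_N\|eA_N(x,y)e\|_\infty\le6C_d\delta^{-1}\|x\|_2\|y\|_2 .
\]
Given $a,b\in L^2(\cM)$, choose $a',b'\in\cM$ close to them in $L^2$ and write
\[
A_N(a,b)=A_N(a',b')+A_N(a-a',b)+A_N(a',b-b').
\]
The bounded case applies to the first term, and the last estimate applies to the other two. This proves \eqref{e:cauchy} for $a$ and $b$.

Let $A$ be the $L^1$ limit of $A_N(a,b)$. Balls of $\cM$ are closed in $L^1(\cM)$, so \eqref{e:cauchy} gives $\|e(A_N(a,b)-A)e\|_\infty\le\delta$ for $N\ge N_0$. We apply this with $2^{-j}\delta$ in place of $\delta$ for all $j\ge1$ and take the infimum of the projections. This proves bilateral almost uniform convergence. \qed

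\section{Proof of Theorem~\ref{second}}\label{s:second}

Let $G$ be the group with generators $g_{j,l}$, where $0\le j\le3$ and $l\in\Z$, and relators
\begin{equation}\label{e:relator}
g_{0,l}\,g_{1,l+r}\,g_{2,l+2r}\,g_{3,l+3r},\qquad l\in\Z,\quad r\ge1 .
\end{equation}
It is important that only positive $r$ occur.

We recall the facts on square complexes that we need. If no vertex link has a cycle of length less than four, then the universal cover is CAT(0), see \cite[Chapter II.5]{BH}. The one-skeleton of a CAT(0) square complex has no multiple edges, each of its four-cycles bounds a square, and any two vertices are joined by finitely many shortest paths, see \cite{C} and \cite{S}.

The presentation complex of $G$ has one vertex. Each edge of its link joins the terminal end of one generator to the initial end of another, so the link is bipartite. It has no multiple edges, because two cyclically consecutive letters of \eqref{e:relator} determine $l$ and $r$. The facts above therefore apply to the Cayley graph of $G$. Since all relators have even length, we obtain two properties.
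\begin{enumerate}
\item Consider a word of length between one and five that involves each generator at most once. If it represents the identity, then it is a cyclic permutation of a relator or of the inverse of a relator.
\item Each element of $G$ is represented by finitely many shortest words.
\end{enumerate}

Let $\sigma$ be the automorphism $g_{j,l}\mapsto g_{j,l+1}$. For $g\ne1$, the set of second indices that occur in shortest words for $g$ is finite and nonempty, and $\sigma$ shifts it by one. So for each $h\in G$, the equation $\sigma^n(g)=h$ has at most one solution $n$. Let $\cM_0$ be the group von Neumann algebra of $G$ with its canonical trace. By density,
\[
\lim_{n\to\infty}\tau(x\sigma^n(y))=\tau(x)\tau(y),\qquad x,y\in\cM_0 .
\]
This mixing property passes to tensor powers and implies ergodicity.

For $0<\varepsilon<1/8$ define
\[
w=i\,g_{0,0}+g_{1,0}+g_{2,0}+g_{3,0},\qquad a_\varepsilon=1+\varepsilon(w+w^*).
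\]
Then $a_\varepsilon\ge0$ and $\tau(a_\varepsilon)=1$. Let $n\ge1$ and expand
\[
Z_n=\tau\big(a_\varepsilon\,\sigma^n(a_\varepsilon)\cdots\sigma^{(k-1)n}(a_\varepsilon)\big)
\]
in powers of $\varepsilon$. In every word that occurs, the second indices increase strictly. The only cyclic permutation of \eqref{e:relator} or of its inverse with this property is \eqref{e:relator} itself, and it carries the coefficient $i$. By property (1),
\[
Z_n=1+i\nu\varepsilon^4+O_k(\varepsilon^6)
\]
uniformly in $n\ge1$. Here $\nu\ge1$ is the number of increasing four-term arithmetic progressions in $\{0,\dots,k-1\}$.

Let $L=\lfloor\pi/(\nu\varepsilon^4)\rfloor$, and consider $a=a_\varepsilon^{\otimes L}$ in $\cM=\cM_0^{\bar\otimes L}$ with the automorphism $\sigma^{\otimes L}$. Its correlation at $n\ge1$ is
\[
Z_n^L=\exp\big(i\pi+O_k(\varepsilon^2)\big).
\]
For small $\varepsilon$, the real part is at most $-1/2$. Taking adjoints and using the invariance of the trace shows $Z_{-n}=\overline{Z_n}$, which covers negative $n$. \qed

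\end{document}
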